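\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
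\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Energy dissipation for 2D Euler with vorticity in $L^p$]{Non-uniqueness and energy dissipation for 2D Euler equations with vorticity in $L^p$, $p<4/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $1<p<4/3$ we construct compactly supported weak solutions to the 2D Euler equations on $\R^2$ with vorticity in $C_tL^p_x$ and in the Hardy space $C_tH^1_x$. Their kinetic energy can be any nonnegative function of class $C^\alpha$ with $\alpha>2p-2$, and the threshold $2p-2$ cannot be lowered.
\end{abstract}

\maketitle

\section{Introduction}

We study the incompressible Euler equations in the plane,
\begin{equation}\label{euler}
\partial_t u+\dv(u\otimes u)+\nabla\Pi=0,\qquad \dv u=0 .
\end{equation}
A \emph{weak solution} is a divergence-free field $u\in C_tL^2_x$ that satisfies the first equation when tested with smooth, compactly supported, divergence-free fields. Smooth solutions conserve the kinetic energy and every $L^p$ norm of the vorticity $\curl u$. For weak solutions this suggests two questions.

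\smallskip
\textbf{Q1}: \emph{For which $p$ does the condition $\curl u\in C_tL^p_x$ force the energy to be constant?}

\smallskip
\textbf{Q2}: \emph{When it does not, which functions of time occur as the energy?}

\subsection{Short literature overview}

Solutions with bounded vorticity are unique \cite{Yud63}. Uniqueness fails for vorticity in $L^1\cap L^p$, $p<\infty$. This was shown with an external force by Vishik \cite{Vis18}, and very recently without force in preprints of Choi \cite{Cho26} and Coiculescu \cite{Coi26}; see also \cite{HQSZ26}. These examples do not bear on \textbf{Q1}, because the energy of an unforced solution is conserved as soon as $p\ge 3/2$ \cite{CCFS08,CLNS16}.

Solutions with non-constant energy go back to Scheffer \cite{Sch93}, and they are now usually built by the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DS09}. Controlling their vorticity is difficult. Bru\`e and Colombo \cite{BC23} reached the Lorentz space $L^{1,\infty}$. Buck and Modena \cite{BM23} obtained solutions on $\R^2$ with any smooth energy profile $e:[0,1]\to[\frac12,1]$ and vorticity in the real Hardy space $H^p$, $2/3<p<1$. In \cite{BM24} they extended this to $0<p<1$ and to compactly supported solutions.

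The first solutions with integrable vorticity and non-constant energy are due to Bru\`e, Colombo and Kumar \cite{BCK24}. They live on $\T^2$ and have vorticity in $C_tL^p_x$ for $p$ slightly larger than $1$; the exponent recorded there is $1+\frac1{6500}$. To our knowledge it has not been improved since. The same authors conjecture that energy conservation can fail for every $p<3/2$. They also state, as an expectation, that smooth positive energy profiles can be prescribed for some $p>1$.

\subsection{Our result}

We answer \textbf{Q1} in the range $p<4/3$, and in that range we answer \textbf{Q2} up to an endpoint.

\begin{thm}[Main Theorem]\label{thm:main}
Let $1<p<\frac43$, $2p-2<\alpha\le1$, $0<q_0\le 1$, and let $B\subset\R^2$ be an open disc. For every $e\in C^\alpha([0,1];[0,\infty))$ there is a weak solution $u\in C([0,1],W^{1,p}(\R^2))$ to \eqref{euler}, vanishing outside $B$, such that
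\begin{enumerate}[(i)]
\item $\int_{\R^2}|u|^2(x,t)\,dx=e(t)$ for all $t\in[0,1]$,
\item $\curl u\in C([0,1],H^q(\R^2))$ for every $q\in[q_0,p]$. In particular the vorticity is continuous in time with values in $H^1$ and in $L^p$.
\end{enumerate}
Given two such profiles $e_1,e_2$, the solutions can be chosen so that $u_1(t)=u_2(t)$ at every time at which $e_1(t)=e_2(t)$.
\end{thm}

\begin{cor}
Let $1<p<\frac43$. In the class $C([0,1],W^{1,p}(\R^2))$ there are two different weak solutions with the same initial datum and strictly decreasing energy. There is also a nonzero weak solution with compact support in space and time.
\end{cor}

\begin{proof}
For the first claim take two different strictly decreasing smooth profiles with $e_1(0)=e_2(0)$. For the second take $0\ne e\in C_c^\infty((0,1))$, $e\geq0$.
\end{proof}

\begin{rem}
\begin{enumerate}
\item Theorem \ref{thm:main} contains the main theorem of \cite{BM23}, and it gives compact support and arbitrarily small Hardy exponents as in \cite{BM24}. Since $B$ can be small, the solutions may also be regarded as solutions on $\T^2$. There the exponent of \cite{BCK24} is replaced by any $p<4/3$, and the expectation about energy profiles is confirmed.
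\item The energy of a solution in this class always belongs to $C^{2p-2}$ (Lemma \ref{lem:holder}). Hence the theorem is false for $\alpha<2p-2$. For H\"older continuous flows, the analogous sharpness was proved in \cite{IO14,DT19}.
\item The range $4/3\le p<3/2$ of the conjecture in \cite{BCK24} remains open. Our result covers the exponents below $4/3$, which is the value from which on the Sobolev embedding makes $u\curl u$ integrable.
\end{enumerate}
\end{rem}

\subsection{Technical novelties}

We take two ideas from \cite{BCK24}: the perturbation consists of concentrated travelling dipoles of variable size, and the error is cancelled on time average. For temporal correctors and time averaging see also \cite{BV19,CL22}. Keeping building blocks apart by small translations is in the spirit of \cite{BMNV23}. The following informal description of what is new is not used in the proofs.

\subsubsection{Turning dipoles}
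A dipole of energy $E$ and speed $U$ contributes about $E^{1-p/2}U^{2p-2}$ to $\int|\curl u|^p$. To reproduce an error of unit length and time scale down to the length $\rho$, it must travel a distance $1/\rho$. It acts on the surrounding fluid by changing its impulse. This force sits in the core, and spreading it over a disc of radius $\rho$ leaves an error of mass $\rho E$. The next generation then has energy $\rho E$ and speed $U/\rho$, which is affordable only if $p<6/5$.

We keep the modulus of the impulse almost constant and move the dipole along a tightly wound spiral, so that the force is almost normal to the path. It is classical that a dipole with net circulation follows a curved path \cite{MvH94}. We use a small, time-dependent circulation to steer. The irrotational flow around the core then carries the normal force to the length $\rho$ without error. What remains has mass $\rho^2E$, and each generation multiplies $\int|\curl u|^p$ by about $\rho^{4-3p}$.

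\subsubsection{A local scale}
To profit from the concentration of the error, we replace the frequency parameter by a length $\ell(x,t)$ that vanishes on the paths of the dipoles. The error is treated separately on each cell of a Whitney covering, and the quantity that decreases along the iteration is a weighted $L^{1-p/2}$ integral of the error.

\subsubsection{Prescribing the energy afterwards}
The iteration ignores the energy. It produces one nonzero solution with compact support in space and time. Any admitted profile is then obtained by placing rescaled copies of this solution in disjoint discs.

\subsection{Notation}

\begin{itemize}
\item We identify $\R^2$ with $\mathbb C$. Products of vector fields are complex products, while $a\cdot\nabla$ is a directional derivative. $B_s$ is the disc of radius $s$ about $0$.
\item We put $\partial=\frac12(\partial_1-i\partial_2)$ and $\D f=2\im\partial^2f$. Since $2\partial u=\dv u+i\curl u$ and $\dv(u\otimes u)=\partial(u^2)+\frac12\nabla|u|^2$, a divergence-free $u\in C_tL^2_x$ is a weak solution if and only if
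\[
\partial_t\curl u+\D(u^2)=0
\]
in distributions. If $u$ is $C^2$ and divergence free, then $\D(u^2)=u\cdot\nabla\curl u$, and therefore $\D(2cu)=c\cdot\nabla\curl u$ for constant $c$.
\item The symbols $*$, $*_t$ and $\star$ denote convolution in space, in time and in space-time.
\item We fix a real radial $\varphi\in C_c^\infty(B_1)$ with $\int\varphi=1$ and $\int|x|^2\varphi=0$, and a real $\eta\in C_c^\infty((-1,1))$ with $\int\eta=1$. We write $\varphi_s=s^{-2}\varphi(\cdot/s)$ and $\eta_s=s^{-1}\eta(\cdot/s)$.
\item $H^q$ is the real Hardy space, so that $H^q=L^q$ for $q>1$, and $[f]_\alpha$ is the H\"older seminorm.
\end{itemize}

\section{Preliminaries}

Let $K(x)=\frac{i}{2\pi\bar x}$ be the Biot--Savart kernel and let $L(x)=\frac{i}{2\pi}\frac{x}{\bar x}$.

\begin{lemma}[Localized kernels]\label{lem:kernels}
The kernels $K^s=K-K*\varphi_s$ and $L^s=L-L*\varphi_s$ vanish outside $\overline{B_s}$, and
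\[
\dv K^s=0,\qquad \curl K^s=\D L^s=\delta_0-\varphi_s,\qquad K^s\in L^1,\qquad |\nabla^jL^s(x)|\le C_j|x|^{-j}.
\]
\end{lemma}

\begin{proof}
We have $\partial L=K$ and $\partial K=\frac i2\delta_0$, which gives the identities. Away from $0$, $K$ is harmonic and $L$ is biharmonic. The mean of a biharmonic function $f$ over a circle of radius $r$ is the value of $f+\frac{r^2}4\Delta f$ at the center. The moment conditions on $\varphi$ therefore give the support. The last bound follows from $L^s=L^1(\cdot/s)$.
\end{proof}

\begin{lemma}[A travelling dipole]\label{lem:dipole}
For every $n\ge2$ there is a real $\omega_*\in C^n_c(B_1)$ such that $V=K*\omega_*$ satisfies $(V-1)\cdot\nabla\omega_*=0$ and, for some $I>0$,
\[
\int\omega_*=0,\qquad \int x\,\omega_*=iI,\qquad\int V^2=I,\qquad |\nabla^jV(x)|\le C(1+|x|)^{-2-j}\quad(j\le n).
\]
\end{lemma}

\begin{proof}
We use the travelling vortex pairs of Smets and Van Schaftingen \cite{SV10}, in the form stated in \cite[Section 2.1]{DDMP23}. For every exponent $\gamma>3$ there are constants $c,C_0>0$, $\mu\in\R$ and a bounded function $\omega\ne0$, even in $x_1$ and odd in $x_2$, with the following property. Its restriction to the upper half plane is compactly supported in a disc contained in that half plane, and in this disc
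\[
\omega=C_0(\Psi-cx_2-\mu)_+^\gamma,\qquad \Psi=(-\Delta)^{-1}\omega .
\]
If $\gamma>n+1$, elliptic regularity gives $\omega\in C^n$, and clearly $(K*\omega-c)\cdot\nabla\omega=0$. After rescaling we have $c=1$ and support in $B_1$. The symmetries give the first two identities, with $I=\int x_2\omega_*>0$, and $\int\omega_*=0$ gives the decay. Finally, test $-\partial_1\omega_*+\D(V^2)=0$ with $x_1x_2$ and with $x_1^2-x_2^2$, which the decay permits. This yields $\re\int V^2=\int x_2\omega_*=I$ and $\im\int V^2=-\int x_1\omega_*=0$.
\end{proof}

\begin{lemma}[Quadrature]\label{lem:quad}
Let $k\ge5$ and $1/h\in\N$. If $g\in C^k(\R^3\times\R/2\pi\Z)$ has support of diameter at most $C_0$, then
\[
\Big|h^4\sum_{P\in h\Z^3}\ \sum_{\theta\in2\pi h\Z/2\pi\Z}g(P,\theta)-\frac1{2\pi}\int g\Big|\le C(k,C_0)\,h^k\|g\|_{C^k}.
\]
\end{lemma}

\begin{proof}
Use the Poisson summation formula and $|\hat g(\xi)|\le C|\xi|^{-k}\|g\|_{C^k}$.
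\end{proof}

The next lemma adapts an argument of Isett \cite{Ise13} and of Colombo and De Rosa \cite{CD18}, based on the commutator of \cite{CET94}.

\begin{lemma}[Regularity of the energy]\label{lem:holder}
Let $1<p<\frac32$ and let $u\in L^\infty_tW^{1,p}_x$ be a weak solution with bounded spatial support. Then $e(t)=\|u(t)\|_{L^2}^2$ belongs to $C^{2p-2}$.
\end{lemma}

\begin{proof}
Let $u_\varepsilon$ be a standard mollification in space, and put $\tau_\varepsilon=(u\otimes u)_\varepsilon-u_\varepsilon\otimes u_\varepsilon$. By the Gagliardo--Nirenberg and Young inequalities,
\[
\|\tau_\varepsilon\|_{L^1}\le C\sup_{|y|\le\varepsilon}\|u(\cdot+y)-u\|_{L^2}^2\le C\varepsilon^{4-4/p},\qquad\|\nabla u_\varepsilon\|_{L^\infty}\le C\varepsilon^{-2/p}.
\]
Moreover $e-\|u_\varepsilon\|_{L^2}^2=\int\operatorname{tr}\tau_\varepsilon$ and $\frac d{dt}\|u_\varepsilon\|_{L^2}^2=2\int\nabla u_\varepsilon:\tau_\varepsilon$. Hence $|e(t)-e(s)|\le C\varepsilon^{4-4/p}+C|t-s|\varepsilon^{4-6/p}$. Take $\varepsilon=|t-s|^{p/2}$.
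\end{proof}

\begin{lemma}[Decomposition of a profile]\label{lem:profile}
Let $0<2p-2<\alpha<\alpha_1\le1$. Let $\beta\in C^{\alpha_1}(\R)$ be nonnegative and supported in $[0,1]$, with $\int\beta=1$. Let $e\in C_c^\alpha(\R)$ be nonnegative and let $\varepsilon>0$. Then there are $n\in\N$, numbers $A_m,\tau_m>0$ and coefficients $c_{m,j}\in[0,A_m]$, finitely many nonzero for each $m$, such that
\[
e(t)=\sum_{m\ge0}\sum_{j\in\Z}c_{m,j}\,\beta\Big(\frac t{\tau_m}-\frac jn\Big),\qquad
\sum_m\big(A_m^{1/2}\tau_m^{1-p}\big)^{1/p}<\infty,\qquad n\sum_m(A_m\tau_m^2)^{1/4}\le\varepsilon .
\]
\end{lemma}

\begin{proof}
Put $\cS f(t)=\frac1n\sum_jf(j\tau/n)\beta(t/\tau-j/n)$. We claim that, with $C_1\ge1$ independent of $f,\tau,n$,
\begin{equation}\label{sampling}
\|f-\cS f\|_\infty+\tau^\alpha[f-\cS f]_\alpha\le C_1\big(\tau^\alpha[f]_\alpha+n^{\alpha-\alpha_1}\|f\|_\infty\big).
\end{equation}
By scaling let $\tau=1$. Then
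\[
f-\cS f=f\,(1-\cS1)+\frac1n\sum_j\big(f-f(j/n)\big)\beta(\cdot-j/n).
\]
Each summand has $C^\alpha$ norm at most $C[f]_\alpha$, and at most $n+1$ summands are nonzero at any point. Also $\|1-\cS1\|_\infty\le Cn^{-\alpha_1}$ and $[\cS1]_{\alpha_1}\le C$, so that $[\cS1]_\alpha\le Cn^{\alpha-\alpha_1}$. This proves \eqref{sampling}.

Let $C_2=1+2C_1$. Since $\alpha>2p-2$, we can fix $\theta\in(0,1)$ with $\theta^{1/2}(\theta/C_2)^{(1-p)/\alpha}<1$. Then fix $n$ with $n^{\alpha-\alpha_1}\le\theta/(8C_1)$. For $A_0>\|e\|_\infty$ and $H_0>[e]_\alpha$ set
\[
A_m=\theta^mA_0,\qquad H_m=C_2^mH_0,\qquad \tau_m^\alpha=\frac{\theta A_m}{8C_1H_m}.
\]
Both series in the statement are convergent geometric series, and the last inequality holds if $H_0$ is large.

Let $e_0=e$ and suppose that $0\le e_m\le A_m$ and $[e_m]_\alpha\le H_m$. With $f_m=(e_m-\theta A_m/2)_+$ and $\tau=\tau_m$ define
\[
e_{m+1}=e_m-\cS f_m=\min\{e_m,\theta A_m/2\}+(f_m-\cS f_m).
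\]
By \eqref{sampling}, $\|f_m-\cS f_m\|_\infty\le\theta A_m/4$ and $[f_m-\cS f_m]_\alpha\le2C_1H_m$. Hence $e_{m+1}\le A_{m+1}$ and $[e_{m+1}]_\alpha\le H_{m+1}$. If $\cS f_m(t)=0$, then $e_{m+1}(t)=e_m(t)\ge0$. Otherwise $f_m$ is positive at a point within distance $\tau_m$ of $t$. Then $e_m(t)\ge\theta A_m/2-H_m\tau_m^\alpha\ge\theta A_m/4$, and again $e_{m+1}(t)\ge0$. Thus $0\le e_{m+1}\le e_m$ and $e_m\to0$ uniformly. Take $c_{m,j}=f_m(j\tau_m/n)/n$.
\end{proof}

We will also use the estimate for $L^p$ atoms \cite[Chapter III.4]{GR85}. Let $0<q\le1<p$, and suppose that $f\in L^p$ vanishes outside a disc $B$ and has vanishing moments of all orders at most $2(1/q-1)$. Then
\begin{equation}\label{atom}
\|f\|_{H^q}\le C|B|^{1/q-1/p}\|f\|_{L^p}.
\end{equation}

\section{Main Proposition}

We describe first the objects on which the iteration acts.

\begin{dfn}[Scales]
For $\kappa\ge1$ consider on $\R^2\times\R$ the metric
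\[
D_\kappa\big((x,t),(x',t')\big)=\max\big\{|x-x'|,\ (\kappa|t-t'|)^{2/3}\big\}.
\]
Its open balls $\cB(P,s)$ are cylinders. A \emph{scale} is a pair $(\kappa,\ell)$ in which $\ell:\R^2\times\R\to[0,1]$ is $1$-Lipschitz for $D_\kappa$. On $\cO=\{\ell>0\}$ we define a local time, a local speed and a local $C^k$ norm by
\[
T=\ell^{3/2}/\kappa,\qquad W=\ell/T\ge1,\qquad|f|_k=\max_{m+j\le k}T^m\ell^j|\partial_t^m\nabla^jf| .
\]
\end{dfn}

\begin{dfn}[Controlled solutions to the Reynolds defect equation]\label{def:controlled}
Let $p$, $k$ and $\nu$ be given. A tuple $(u,R,\kappa,\ell)$, where $(\kappa,\ell)$ is a scale, is \emph{controlled} if the following hold.
\begin{enumerate}[(a)]
\item The complex-valued functions $u\in C(\R,W^{1,1})\cap L^\infty(\R,W^{1,p})$ and $R\in L^\infty(\R,L^1)$ have compact support in $\R^2\times\R$, and in distributions
\[
\partial_t\curl u+\D(u^2)=\D R,\qquad\dv u=0 .
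\]
\item $R=0$ outside $\cO$. On $\cO$, the functions $u$ and $R$ are $C^k$, with $|u|_k\le\nu W$ and $|R|_k\le\nu^5W^2$.
\item The \emph{cost}
\[
\cC=\sup_t\int_{\{x:(x,t)\in\cO\}}\cA^{1-p/2}\,T^{-p}\,dx,\qquad\cA(P)=\sup_{\cB(P,\ell(P)/2)}W^{-2}|R|_k,
\]
is finite. (The function $\cA$ is lower semicontinuous.)
\end{enumerate}
\end{dfn}

\begin{prop}[Main Proposition]\label{prop:main}
Let $1<p<\frac43$. There are $k\in\N$, $\nu\in(0,1)$ and $M>0$ with the following property. For every controlled tuple $(u,R,\kappa,\ell)$ with cost $\cC$ there is a controlled tuple $(u_1,R_1,\kappa_1,\ell_1)$ with cost $\cC_1$ such that
\begin{enumerate}[(i)]
\item $\cC_1\le\frac12\cC$ and $\ell_1\le\frac12\ell$,
\item $\|\nabla(u_1-u)(t)\|_{L^p}^p\le M\cC$ for all $t$,
\item $\|R_1(t)\|_{L^1}\le M\cC^{2/(2-p)}$ for all $t$,
\item if $(x,t)$ lies in the support of $u_1-u$ or of $R_1$, then there is $(x',t')\in\supp R$ with $|x-x'|\le\sup\ell$ and $|t-t'|\le\sup\ell$.
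\end{enumerate}
\end{prop}

\begin{proof}[Proof of the Main Theorem assuming Proposition \ref{prop:main}]
Decreasing $\alpha$, we may assume $2p-2<\alpha<\frac23$. Choose $p<p_1<p_2<\frac43$ with $\alpha_1:=2p_1-2>\alpha$.

\emph{Step 1: one nonzero solution.} Let $\chi\in C_c^\infty(\R)$ equal $1$ on $[-3,3]$, and set
\[
u_0=\chi(t)\,K*(\varphi_1-\varphi_2),\qquad R_0=\chi'(t)\,L*(\varphi_1-\varphi_2).
\]
By Lemma \ref{lem:kernels} these functions are smooth and compactly supported, and $\partial_t\curl u_0=\D R_0$. The vorticity is radial, so $\D(u_0^2)=0$. With $\ell_0\equiv1$ and $\kappa_0$ large, the tuple is controlled.

Iterate Proposition \ref{prop:main} with exponent $p_2$. By (i) and (iv), all supports lie in one compact set, and $u_n(0)=u_0(0)\ne0$ for every $n$. By (i)--(iii), $u_n$ converges in $C_tW^{1,1}_x\cap L^\infty_tW^{1,p_2}_x$, hence in $C_tL^2_x$, and $R_n\to0$ in $L^\infty_tL^1_x$. The limit $u^*$ is a nonzero weak solution with compact support. By interpolation it belongs to $C(\R,W^{1,p_1})$.

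The equations are invariant under translations and under $u\mapsto\frac s\tau u(\frac xs,\frac t\tau)$. We may therefore assume that $\supp u^*\subset B_{s_*}\times[0,1]$ for some $s_*$, and that $\beta(t)=\|u^*(t)\|_{L^2}^2$ has integral $1$. By Lemma \ref{lem:holder}, $\beta\in C^{\alpha_1}$.

\emph{Step 2: the energy.} Extend $e$ to a nonnegative function in $C_c^\alpha(\R)$ and apply Lemma \ref{lem:profile}. If $\varepsilon$ is small, we can place in $B$ pairwise disjoint discs of radius $s_*(A_m\tau_m^2)^{1/4}$, with centers $x_{m,j}$ indexed by $m\ge0$ and $j\in\Z/n\Z$. For $c_{m,j}>0$ put $s=(c_{m,j}\tau_m^2)^{1/4}$ and
\[
u_{m,j}(x,t)=\frac s{\tau_m}\,u^*\Big(\frac{x-x_{m,j}}s,\frac t{\tau_m}-\frac jn\Big).
\]
This solution has energy $c_{m,j}\beta(t/\tau_m-j/n)$, and $\|\nabla u_{m,j}(t)\|_{L^p}^p\le CA_m^{1/2}\tau_m^{1-p}$. Two copies in the same disc are never nonzero at the same time, so the product of any two different copies vanishes. Hence $\|\nabla\sum_ju_{m,j}(t)\|^p_{L^p}\le CnA_m^{1/2}\tau_m^{1-p}$, and $\sum_m\sum_ju_{m,j}$ converges in $C_tW^{1,p}_x$ to a weak solution with energy $e$.

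\emph{Step 3: Hardy spaces.} Let $B$ be centered at $0$, and take an integer $n\ge2$ with $n>2(1/q_0-1)$. Apply Step 2 with the profile $e/(2n)$ in a disc contained in $B\cap\{0<\arg x<\pi/n\}$. Let $u$ be the sum of the $2n$ images of this solution under the group generated by $x\mapsto e^{2\pi i/n}x$ and $x\mapsto\bar x$. The images have disjoint supports, so $u$ is a solution with energy $e$.

Its vorticity is invariant under the rotation and odd under the reflection. If $a+b<n$, then $\int x^a\bar x^b\curl u\,dx=0$, by the rotation when $a\ne b$ and by the reflection when $a=b$. Applying \eqref{atom} to $\curl u(t)$ and to $\curl u(t)-\curl u(s)$ gives (ii) for $q_0\le q\le1$. For $1<q\le p$ use H\"older's inequality.

\emph{Step 4: two profiles.} Let $e_0=\min\{e_1,e_2\}$ and take two disjoint discs in $B$. Construct $v_0$ with energy $e_0$ in the first disc, and $v_j$ with energy $e_j-e_0$ in the second, for $j=1,2$. Then $u_j=v_0+v_j$ has energy $e_j$. If $e_1(t)=e_2(t)$, then $v_1(t)=v_2(t)=0$.
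\end{proof}

\section{The Building Blocks}\label{sec:blocks}

From now on $p\in(1,\frac43)$ is fixed. The parameters are chosen in the following order.

\medskip
\begin{center}
\begin{tabular}{l|l}
Parameter & meaning\\ \hline
$N$ & an integer with $N(4-3p)\ge14$\\
$k=12N$ & number of derivatives\\
$h\ll1$, $1/h\in\N$ & size and lifetime of an orbit\\
$\rho=h^N$ & radius at which a dipole is cut off; its speed is about $1/\rho$\\
$\lambda=h\rho$ & ratio of consecutive scales; the angular frequency is $1/\lambda$\\
$\nu\ll1$ & the constant in Definition \ref{def:controlled}, small depending on $h$
\end{tabular}
\end{center}
\medskip

We fix the dipole of Lemma \ref{lem:dipole} with $n=k+2$, and a function $b\in C_c^\infty(\R;[0,1])$ that is positive exactly on $(-1,1)$. Constants in $\lesssim$ and $\sim$ depend only on $p$, $k$ and the fixed profiles. Constants in $\lesssim_h$ may also depend on $h$. No constant depends on $\nu$ or on the tuple to which the proposition is applied.

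\subsection{The orbits}

Let
\[
\Gamma(\theta)=-i\big(2e^{i\theta}+\tfrac16e^{3i\theta}-\tfrac12e^{-i\theta}\big),\qquad\text{so that}\qquad\Gamma'(\theta)=(2+\cos2\theta)e^{i\theta}.
\]
This is a strictly convex closed curve, symmetric about $0$. Hence $(s,\theta)\mapsto s\Gamma(\theta)$ is a diffeomorphism of $(0,\infty)\times\R/2\pi\Z$ onto $\mathbb C\setminus\{0\}$. From here on $\alpha$ denotes an index in $\{0,1,2,3\}$, and
\[
\Gamma_\alpha=e^{i\pi\alpha/4}\Gamma,\qquad\Xi_\alpha(s,\theta)=(2+s)\Gamma_\alpha'(\theta)+\rho\Gamma_\alpha(\theta).
\]
A \emph{label} is a tuple $d=(\alpha,x_d,t_d,\theta_d)$. Its orbit is the spiral
\[
Y_d(t)=x_d+(2h+t-t_d)\,\Gamma_\alpha(\theta_d+t/\lambda),\qquad t\in J_d=[t_d-h,t_d+h].
\]
The velocity $\xi=Y_d'=|\xi|e^{i\vartheta}$ satisfies
\begin{equation}\label{xi}
\xi(t)=\rho^{-1}\Xi_\alpha\big(\tfrac{t-t_d}h,\theta_d+\tfrac t\lambda\big),\qquad|\xi|\sim\rho^{-1},\qquad|\xi^{(m)}|\lesssim\rho^{-1}\lambda^{-m}\quad(m\le k+2).
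\end{equation}

\subsection{Turning dipoles}

Let $0<A\le\nu^5$, and put
\begin{equation}\label{Phi}
r_*=\rho A^{1/2},\qquad\Phi(s)=1+\frac\rho s+\frac{r_*}{(r_*+s)^2}.
\end{equation}
Take a label $d$ and a number $0<r_d\le r_*$. In this subsection $b$ stands for $b(\frac{t-t_d}h)$, and $y$ is the position relative to the center of the dipole. For $t$ in the interior of $J_d$ we define the radius $r$, the circulation $\gamma$ and the stress $\sigma$ by
\[
a=r_d\,b^{k+1},\qquad r=a\,(\rho|\xi|)^{-1/2},\qquad\gamma=Ir^2\vartheta',\qquad\sigma=Ir^2\xi^2 .
\]
The building block $w$ is given by
\[
\zeta_0=\frac{|\xi|}r\,\omega_*\Big(\frac{e^{-i\vartheta}y}r\Big),\qquad\zeta=\zeta_0+\gamma\varphi_r,\qquad z=K*\zeta,\qquad w=z-z*\varphi_\rho=K^\rho*\zeta .
\]

\begin{prop}[Building blocks]\label{prop:block}
The field $w$ is divergence free, and
\begin{equation}\label{blockeq}
(\partial_t-\xi\cdot\nabla)\curl w+\D(w^2)=\D(\sigma\varphi_\rho+E)
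\end{equation}
for a function $E$. Both $w$ and $E$ vanish for $|y|\ge2\rho$. Extended by zero in time, they are $C^k$ on $\{y\ne0\}$, and for $m+j\le k$
\begin{align}
|\partial_t^m\nabla^jw|&\lesssim\frac{r_*^2}{\rho\,(r_*+|y|)^2}\ \rho^{-m}|y|^{-m-j},\label{west}\\
|\partial_t^m\nabla^jE|&\lesssim h^{-2}A\,\Phi(|y|)\ \rho^{-m}|y|^{-m-j}.\label{Eest}
\end{align}
Moreover $w\in C(\R,W^{1,1})$, and $\|\nabla w(t)\|_{L^q}^q\lesssim_hA^{1-q/2}$ for $q\in\{1,p\}$.
\end{prop}

\begin{proof}
\emph{The equation.} Let $F=(\partial_t-\xi\cdot\nabla)\zeta+z\cdot\nabla\zeta$. Like $\zeta$, it is supported in $B_r$. We have $\curl w=\zeta-\zeta*\varphi_\rho$ and $z\cdot\nabla\zeta=\D(z^2)$. By Lemma \ref{lem:kernels}, \eqref{blockeq} holds with
\[
E=(w^2-z^2)+(z^2*\varphi_\rho-\sigma\varphi_\rho)+F*L^\rho .
\]
Outside $B_r$ the functions $z$ and $z^2$ are antiholomorphic. For $|y|>\rho+r$ the mean value property gives $z*\varphi_\rho=z$ and $z^2*\varphi_\rho=z^2$, so that $w=E=0$ there. Since $r\lesssim r_*\le\nu^{5/2}$, we may assume $r<\rho$ and $r_*\le\rho^3$.

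\emph{The velocity.} Put $\varpi=1/(\lambda b)$. For $m\le k+1$, the $m$-th derivative of each of the functions $r$, $1/r$, $\xi$, $|\xi|$, $e^{i\vartheta}$ is bounded by a constant times $\varpi^m$ times the modulus of the function. Also $|\gamma^{(m)}|\lesssim\lambda^{-1}r^2\varpi^m$. We write $f=O_*(g)$ if
\[
|\partial_t^m\nabla^jf|\lesssim g\,\varpi^m(r+|y|)^{-j}\qquad\text{for }m+j\le k .
\]
The field $z_0=K*\zeta_0=\xi V(e^{-i\vartheta}y/r)$ satisfies $\int z_0^2=\sigma$, and
\[
z_0=O_*\Big(\frac{r^2}{\rho(r+|y|)^2}\Big),\qquad z-z_0=\gamma K*\varphi_r=O_*\Big(\frac{r^2}{\lambda(r+|y|)}\Big).
\]
For $|y|\le3\rho$ the second bound is dominated by the first. Next, $z*\varphi_\rho=\zeta*(K*\varphi_\rho)$, where $\int\zeta=\gamma$, $\int|y||\partial_t^m\zeta|\lesssim\rho^{-1}r^2\varpi^m$ and $|\nabla^j(K*\varphi_\rho)|\lesssim\rho^{-1-j}$. A first order Taylor expansion of the kernel gives, for $|y|\le3\rho$,
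\[
z*\varphi_\rho=O_*(\rho^{-3}r^2),\qquad\text{hence}\qquad w=O_*\Big(\frac{r^2}{\rho(r+|y|)^2}\Big).
\]
In particular $\|\nabla w\|_{L^q}^q\lesssim\rho^{-q}r^{2-q}$. This gives the stated bound, and also continuity in $W^{1,1}$ at the ends of $J_d$.

To remove the negative powers of $b$ we use, for $|y|\le2\rho$,
\begin{equation}\label{convert}
r\,b^{-k-1}\lesssim r_*,\qquad\frac r{r+|y|}\lesssim\frac{r_*}{r_*+|y|},\qquad\frac1\lambda\lesssim\frac1{\rho(r_*+|y|)}.
\end{equation}
The second inequality gives \eqref{west} for $m=0$. For $1\le m\le k$ it follows from
\[
\frac{r^2\varpi^m}{(r+|y|)^2}\lesssim\frac{r_*^2\,\lambda^{-m}}{(r_*+|y|)\,|y|}\lesssim\frac{r_*^2}{(r_*+|y|)^2}\,(\rho|y|)^{-m}.
\]

\emph{The first two terms of $E$.} Let $|y|\le2\rho$. The bounds above give
\[
w^2-z^2=O_*\big(\rho^{-4}r^4(r+|y|)^{-2}\big).
\]
They also give $\int|y||\partial_t^m(z_0^2)|\lesssim\rho^{-2}r^3\varpi^m$ and $\int_{B_{3\rho}}|\partial_t^m(z^2-z_0^2)|\lesssim\rho^{-1}\lambda^{-1}r^3\varpi^m$. Together with $\int z_0^2=\sigma$, this yields
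\[
z^2*\varphi_\rho-\sigma\varphi_\rho=O_*(\rho^{-5}r^3).
\]
By \eqref{convert}, $r_*^2=\rho^2A$ and $r_*\le\rho^3$, both terms satisfy \eqref{Eest}.

\emph{The last term of $E$.} By Lemma \ref{lem:dipole}, $(z_0-\xi)\cdot\nabla\zeta_0=0$. Therefore
\[
F=\partial_t\zeta+(z-z_0)\cdot\nabla\zeta_0+\gamma(z-\xi)\cdot\nabla\varphi_r=O_*\Big(\frac\varpi{\rho r}\Big).
\]
We compute two moments of $F$. The kernel $K$ is odd, so $\int z\zeta=0$. Moreover $\int y\zeta=iIr^2\xi=iI\rho^{-1}a^2e^{i\vartheta}$. Hence
\begin{equation}\label{moments}
\int F=\gamma',\qquad\int yF=\frac d{dt}\big(iI\rho^{-1}a^2e^{i\vartheta}\big)+\gamma\xi=iI\rho^{-1}(a^2)'e^{i\vartheta}.
\end{equation}
In the last step the term containing $\vartheta'$ is cancelled by $\gamma\xi$. This is the purpose of the circulation.

Now $\gamma=I\rho^{-1}a^2\vartheta'/|\xi|$ and $|(a^2)^{(m)}|\lesssim r_*^2h^{-m}$. So the $m$-th derivatives of the two moments are $\lesssim h^{-2}A\lambda^{-m}$ and $\lesssim h^{-1}\rho A\lambda^{-m}$, respectively. For $|y|\ge2r$ we expand $L^\rho(y-\cdot)$ to second order and obtain
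\[
|\partial_t^m\nabla^j(F*L^\rho)|\lesssim|y|^{-j}\Big(\frac A{h^2\lambda^m}+\frac{\rho A}{h\lambda^m|y|}+\frac{r^3\varpi^{m+1}}{\rho(r+|y|)^2}\Big).
\]
For $|y|\le2r$ we put all derivatives on $F$ and use $|L^\rho|\lesssim1$. The resulting bound $\rho^{-1}r^{1-j}\varpi^{m+1}$ is dominated by the last term above. By \eqref{convert},
\[
\frac{r^3\varpi^{m+1}}{\rho(r+|y|)^2}\lesssim\frac A{h\lambda^m}\,\frac{r_*}{(r_*+|y|)^2},
\]
and \eqref{Eest} follows.

Finally, let $t$ tend to an end of $J_d$. Then $rb^{-k}\to0$, and all derivatives of the moments \eqref{moments} tend to zero. The estimates in terms of $r$ show that all derivatives of $w$ and $E$ of order at most $k$ tend to zero, locally uniformly in $y\ne0$. So the extensions by zero are $C^k$ there.
\end{proof}

\subsection{The averaged stress}

Define
\[
G_\alpha(x,t,\theta)=\frac1h\,b\Big(\frac th\Big)^{2k+2}\ \frac{\Xi_\alpha^2}{|\Xi_\alpha|}\Big(\frac th,\theta\Big)\ \varphi_\rho\big(x-(2h+t)\Gamma_\alpha(\theta)\big),
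\]
and let $\overline G_\alpha(x,t)$ be its mean value in $\theta$. By \eqref{xi}, the main stress of a dipole moving along $Y_d$ is
\begin{equation}\label{Sd}
S_d:=\sigma(t)\,\varphi_\rho(x-Y_d(t))=Ih\rho^{-2}r_d^2\ G_\alpha(x-x_d,t-t_d,\theta_d+t/\lambda).
\end{equation}
The function $\overline G_\alpha$ is smooth and supported in $\{|x|\le9h,\ |t|\le h\}$, and $\|\overline G_\alpha\|_{L^1(\R^3)}\lesssim1$. The mean value of $(\Gamma')^2/|\Gamma'|=(2+\cos2\theta)e^{2i\theta}$ is $\frac12$. Hence
\begin{equation}\label{mass}
\int_{\R^3}\overline G_\alpha=i^\alpha\mu,\qquad\mu=\frac12\int(2+s)\,b(s)^{2k+2}\,ds+O(\rho),\qquad|\mu|\sim1 .
\end{equation}

\section{The perturbations}

Let $(u,R,\kappa,\ell)$ be controlled, with cost $\cC$.

\subsection{The cells}

Choose a maximal family of points $P_Q\in\cO$ for which the balls $\cB(P_Q,\ell_Q/100)$ are disjoint, where $\ell_Q=\ell(P_Q)$. We also write $T_Q=T(P_Q)$ and $W_Q=W(P_Q)$. Put
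\[
Q=\cB(P_Q,\ell_Q/10),\qquad Q^*=\cB(P_Q,\ell_Q/5),
\]
and call $Q$, $Q'$ \emph{neighbors} if $Q^*\cap Q'^*\ne\emptyset$. The Lipschitz property of $\ell$ has the usual consequences. On $Q^*$ we have $\frac45\ell_Q\le\ell\le\frac65\ell_Q$. The balls $\cB(P_Q,\ell_Q/40)$ cover $\cO$. Neighbors have comparable size, so by comparison of volumes every cell has a bounded number of neighbors. The family is countable and locally finite in $\cO$.

By \emph{the units of $Q$} we mean that $P_Q$ is moved to the origin and that $x,t,u,R$ are divided by $\ell_Q,T_Q,W_Q,W_Q^2$. This preserves the equation and turns $\kappa$, $\ell_Q$, $T_Q$, $W_Q$ into $1$. There is a smooth partition of unity $(\chi_Q)$ on $\cO$ such that, in these units, $\supp\chi_Q\subset\cB(0,\frac1{20})$ and $\|\chi_Q\|_{C^k}\lesssim1$. Set
\[
A_Q=\sup_{Q^*}W^{-2}|R|_k\le\nu^5,\qquad R_Q=\chi_QR .
\]
In the units of $Q$ we have $\|R_Q\|_{C^k}\lesssim A_Q$ and $\|u\|_{C^k(Q^*)}\lesssim\nu$.

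In the original units, define the mass and the cost of a cell by
\[
\cM_Q=A_QW_Q^2\ell_Q^2,\qquad\cC_Q=A_Q^{1-p/2}\ell_Q^2T_Q^{-p}=\cM_Q^{1-p/2}W_Q^{2p-2}.
\]
If $P\in Q^*$, then $Q^*\subset\cB(P,\ell(P)/2)$, so $\cA\ge A_Q$ on $Q^*$. Let $\sum^t$ denote the sum over the cells for which $Q^*$ meets $\R^2\times\{t\}$. By bounded overlap, and since $W_Q\ge1$,
\begin{equation}\label{sums}
{\sum}^t\cC_Q\lesssim\cC,\qquad{\sum}^t\cM_Q\le\Big({\sum}^t\cC_Q\Big)^{2/(2-p)}\lesssim\cC^{2/(2-p)}.
\end{equation}
Nothing is added in cells with $A_Q=0$. Unless stated otherwise, a statement about a cell $Q$ is made in the units of $Q$, with $A=A_Q$ and with $r_*$, $\Phi$ as in \eqref{Phi}.

\subsection{The coefficients}

\begin{lemma}\label{lem:coeff}
There are functions $c_\alpha\ge0$, supported in $\cB(0,\frac1{15})$, with $\|c_\alpha\|_{C^k}\lesssim A$, such that $g=\sum_\alpha c_\alpha\star\overline G_\alpha$ satisfies
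\[
\|R_Q+g\|_\infty\lesssim h^kA,\qquad\|g\|_{C^k}\lesssim A .
\]
\end{lemma}

\begin{proof}
Fix cutoffs $0\le\psi_0,\dots,\psi_{k-1}\le1$ supported in $\cB(0,\frac1{15})$, with $\psi_0=1$ on $\cB(0,\frac1{20})$ and $\psi_{n+1}=1$ near $\supp\psi_n$. Starting from $f_0=-R_Q$, define
\[
c_{\alpha,n}=\|f_n/\mu\|_\infty\psi_n+\tfrac12\re(i^{-\alpha}f_n/\mu),\qquad f_{n+1}=f_n-\sum_\alpha c_{\alpha,n}\star\overline G_\alpha .
\]
If $h$ is small, then inductively $\psi_n=1$ on $\supp f_n$, and so $c_{\alpha,n}\ge0$. Since $\sum_\alpha i^\alpha\mu c_{\alpha,n}=f_n$, we have
\[
f_{n+1}=\sum_\alpha\big(i^\alpha\mu\,c_{\alpha,n}-c_{\alpha,n}\star\overline G_\alpha\big).
\]
By \eqref{mass}, $\|f_{n+1}\|_{C^j}\lesssim h\|f_n\|_{C^{j+1}}$ for $j<k$, while $\|f_{n+1}\|_{C^k}\lesssim\|f_n\|_{C^k}$. Take $c_\alpha=\sum_{n<k}c_{\alpha,n}$. Then $R_Q+g=-f_k$.
\end{proof}

The labels of the cell $Q$ are all $d=(\alpha,x_d,t_d,\theta_d)$ with
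\[
(x_d,t_d)\in h^2\Z^3,\qquad\theta_d\in2\pi h\Z/2\pi\Z,\qquad c_\alpha(x_d,t_d)>0 .
\]
We write $d\in Q$. There are $\lesssim h^{-7}$ of them. We choose
\[
r_d^2=I^{-1}h^6\rho^2c_\alpha(x_d,t_d),
\]
so that $r_d\le r_*$ for small $h$. By \eqref{Sd},
\[
S_Q:=\sum_{d\in Q}S_d=h^7\sum_{d\in Q}c_\alpha(x_d,t_d)\,G_\alpha(x-x_d,t-t_d,\theta_d+t/\lambda).
\]
The next lemma says that $S_Q$ is close to $g$ after averaging in space alone, and also after averaging in time alone.

\begin{lemma}\label{lem:average}
The smooth function $f=S_Q-g$ satisfies $\|f\|_{C^{k+3}}\lesssim_hA$ and
\[
|\partial_t^m\nabla^jf|\lesssim\rho^{-2}A\,\rho^{-2m-j}\quad(m+j\le k),\qquad\|\varphi_h*f\|_\infty+\|\eta_h*_tf\|_\infty\lesssim\rho^{-2}h^kA .
\]
\end{lemma}

\begin{proof}
Only $\lesssim h^{-4}$ labels contribute at a given point, and $|G_\alpha|\lesssim h^{-1}\rho^{-2}$. Each derivative of $G_\alpha$ in $x$ or $t$ costs a factor $\rho^{-1}$, and each derivative in $\theta$ costs $h\rho^{-1}$. As $h\rho^{-1}\lambda^{-1}=\rho^{-2}$, the derivative bounds for $S_Q$ follow. For $g$ use Lemma \ref{lem:coeff} and the smoothness of $\overline G_\alpha$.

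\emph{Average in space.} In the variables $(x/h,t/h,\theta)$, the function $h^3\varphi_h*G_\alpha$ has bounded support and $C^k$ norm $\lesssim1$. Fix $(x,t)$ and apply Lemma \ref{lem:quad} in the variables $(x_d/h,t_d/h,\theta_d)$. This gives $|\varphi_h*S_Q-\varphi_h*g|\lesssim h^kA$.

\emph{Average in time.} Fix $(x,t)$ and $d$, and let
\[
H(s,\theta)=\eta_h(t-s)\,(G_\alpha-\overline G_\alpha)(x-x_d,s-t_d,\theta).
\]
This function has mean zero in $\theta$. Let $\partial_\theta^{-1}$ denote the primitive with mean zero. Integrating by parts $k$ times,
\[
\Big|\int H(s,\theta_d+s/\lambda)\,ds\Big|=\lambda^k\Big|\int(\partial_s^k\partial_\theta^{-k}H)(s,\theta_d+s/\lambda)\,ds\Big|\lesssim\frac{(\lambda/\rho)^k}{h\rho^2}=\frac{h^k}{h\rho^2}.
\]
So we may replace $G_\alpha$ by $\overline G_\alpha$ in $\eta_h*_tS_Q$, with a total error $\lesssim\rho^{-2}h^kA$.

Next, $\eta_h*_t\overline G_\alpha=\varphi_\rho*H_\alpha$, where $H_\alpha(\cdot,t)$ is the image of the measure
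\[
\eta_h(t-hs)\,b(s)^{2k+2}\,\frac{\Xi_\alpha^2}{|\Xi_\alpha|}(s,\theta)\,\frac{ds\,d\theta}{2\pi}
\]
under the map $(s,\theta)\mapsto h(2+s)\Gamma_\alpha(\theta)$. This map is a diffeomorphism near $\{|s|\le1\}$. Hence, in the variables $(x/h,t/h)$, the function $h^3H_\alpha$ has bounded support and $C^k$ norm $\lesssim1$. The same is then true of $h^3\eta_h*_t\overline G_\alpha$. By Lemma \ref{lem:quad}, the modified sum differs from $\eta_h*_tg$ by $\lesssim h^kA$.
\end{proof}

\subsection{The time corrector}

Define
\[
Z_Q(t)=\int_{-\infty}^t(f-\eta_h*_tf)(s)\,ds,\qquad v_Q=-K^h*\D Z_Q .
\]
Since $\int\eta=1$, the function $Z_Q$ has compact support in time. By Lemmas \ref{lem:kernels} and \ref{lem:average}, $v_Q\in C_c^\infty(Q)$ is divergence free and
\begin{equation}\label{vest}
\|v_Q\|_{C^k}\lesssim_hA .
\end{equation}
Moreover $\partial_t\curl v_Q=-\D(f-\varphi_h*f-\eta_h*_tf+\varphi_h*\eta_h*_tf)$. Therefore
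\begin{equation}\label{veq}
\partial_t\curl v_Q+\D(R_Q+S_Q)=\D R_Q^{\rm av},\qquad R_Q^{\rm av}:=R_Q+g+\varphi_h*f+\eta_h*_tf-\varphi_h*\eta_h*_tf .
\end{equation}
Returning to the original units, let $v=\sum_Qv_Q$ and $\tilde u=u+v$. Since $A_{Q'}\le\nu^5$ for all neighbors $Q'$, we have $\|\tilde u\|_{C^k(Q^*)}\lesssim\nu$ in the units of $Q$, provided $\nu$ is small.

\subsection{The trajectories}

Each dipole is also carried along by $\tilde u$. For $d\in Q$ let $X_d$ solve on $J_d$
\[
X_d'=\xi_d+\tilde u(X_d,t),\qquad X_d(t_d)=Y_d(t_d)+e_d,
\]
where $\xi_d=Y_d'$ and $e_d$ is a constant shift.

\begin{lemma}\label{lem:traj}
The shifts can be chosen so that, for every $d\in Q$:
\begin{enumerate}[(i)]
\item $|X_d^{(m)}|\lesssim\rho^{-m}h^{1-m}$ and $\big|\frac{d^m}{dt^m}\tilde u(X_d,t)\big|\lesssim\nu\rho^{-m}h^{1-m}$ for $1\le m\le k$,
\item $\|X_d-Y_d\|_{C^k}\lesssim_h\nu^{1/5}$,
\item $|X_d-X_{d'}|\gtrsim\nu^{1/2}$ on $J_d\cap J_{d'}$, for every label $d'\ne d$ of $Q$ or of a neighbor of $Q$.
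\end{enumerate}
\end{lemma}

\begin{proof}
We take $|e_d|\le\nu^{1/5}$. Then $X_d$ stays in $Q$ and $|X_d-Y_d-e_d|\lesssim\nu$. Item (i) follows by induction from \eqref{xi} and the chain rule, and it implies (ii).

For (iii), enumerate the labels of all cells and choose the shifts one after the other. At the turn of $d\in Q$ we require $|Y_d+e_d-Y_{d'}-e_{d'}|\ge\nu^{1/2}$ on $J_d\cap J_{d'}$, for all earlier labels $d'$ of $Q$ and of its neighbors. This excludes the $\nu^{1/2}$-neighborhoods of $\lesssim h^{-7}$ curves of length $\lesssim\rho^{-1}$. The excluded area is $\lesssim_h\nu^{1/2}$, which for small $\nu$ is less than the available area $\pi\nu^{2/5}$. The true trajectories differ from the shifted orbits by $\lesssim\nu$, and (iii) follows.
\end{proof}

Let $w_d(x,t)=w(x-X_d(t),t)$ and $E_d(x,t)=E(x-X_d(t),t)$, where $w$ and $E$ are given by Proposition \ref{prop:block} for the label $d$. For small $h$ and $\nu$ they are supported in $Q$. By Lemma \ref{lem:traj}(i) and $|y|\le2\rho\le h$, the bounds \eqref{west} and \eqref{Eest} hold for $w_d$ and $E_d$, with $y=x-X_d(t)$. In the original units, the new velocity is
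\[
u_1=u+\sum_Q\Big(v_Q+\sum_{d\in Q}w_d\Big).
\]

\section{Estimates of the perturbations}

\subsection{The new scale}

Let $\cK$ be the union of the curves $\{(X_d(t),t):t\in J_d\}$ over all labels. It is relatively closed in $\cO$ and has measure zero. Set
\[
\kappa_1=\lambda^{-1/2}\kappa,\qquad\delta=\operatorname{dist}_{D_{\kappa_1}}(\cdot,\cK),\qquad\ell_1=\min\{\lambda\ell,\delta\}.
\]
Since $D_{\kappa_1}\ge D_\kappa$, this is a scale, with $\cO_1=\cO\setminus\cK$. We denote its local time, speed and norm by $T_1$, $W_1$ and $|\cdot|_{k,1}$. On $Q^*$, in the units of $Q$,
\begin{equation}\label{newscale}
\ell_1\sim\min\{\lambda,\delta\},\qquad W_1^{-2}=\lambda\ell_1,\qquad T_1=\lambda^{1/2}\ell_1^{3/2}\lesssim\lambda\ell_1 .
\end{equation}
We also have $\ell_1\le\delta(x,t)\le|x-X_d(t)|$ for $t\in J_d$. Hence \eqref{west} and \eqref{Eest} give, for $d\in Q$,
\begin{equation}\label{newnorm}
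|w_d|_{k,1}\lesssim\frac{r_*^2}{\rho(r_*+|x-X_d|)^2},\qquad|E_d|_{k,1}\lesssim h^{-2}A\,\Phi(\delta)\one_{\{\delta\le2\rho\}}.
\end{equation}

\begin{lemma}\label{lem:measure}
For every $t$, every $s_0\le4\rho$ and every nonincreasing $\psi\ge0$,
\[
\int_{\{x:(x,t)\in Q^*,\ \delta\le s_0\}}\psi(\delta)\,dx\lesssim h^{-7}\int_0^{s_0}\psi(s)\,s\,ds .
\]
\end{lemma}

\begin{proof}
Let $(x,t)\in Q^*$ and $\delta(x,t)\le s\le4\rho$. Then $|x-X_d(t')|\le2s$ and $|t-t'|\le\lambda^{1/2}(2s)^{3/2}$ for some $t'\in J_d$ and some label $d$ of $Q$ or of a neighbor. In such a time $X_d$ moves by $\lesssim\rho^{-1}\lambda^{1/2}s^{3/2}\lesssim s$. So $x$ lies within distance $\lesssim s$ of $X_d(t^*)$, where $t^*$ is the point of $J_d$ closest to $t$. The set of these $x$ therefore has area $\lesssim h^{-7}s^2$. The layer cake formula gives the claim.
\end{proof}

\subsection{The new velocity}

\begin{lemma}\label{lem:velocity}
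In the original units, $u_1\in C(\R,W^{1,1})$ and $\|\nabla(u_1-u)(t)\|_{L^p}^p\lesssim_h\cC$. On $\cO_1$ the field $u_1$ is $C^k$, and $|u_1|_{k,1}\le\nu W_1$.
\end{lemma}

\begin{proof}
Let $u_Q=v_Q+\sum_{d\in Q}w_d$. By Proposition \ref{prop:block} and \eqref{vest}, $\|\nabla u_Q(t)\|_{L^q}^q\lesssim_hA^{1-q/2}$ for $q\in\{1,p\}$. In the original units this reads
\begin{equation}\label{uQ}
\|\nabla u_Q(t)\|_{L^p}^p\lesssim_h\cC_Q,\qquad\|\nabla u_Q(t)\|_{L^1}\lesssim_h\cM_Q^{1/2}\le\ell_Q^{p-1}\cC_Q .
\end{equation}
For the last inequality note that $\cM_Q^{1/2}=\cC_Q(A_Q\ell_Q^2/W_Q^2)^{(p-1)/2}$. Bounded overlap and \eqref{sums} give the $L^p$ estimate.

Since $R$ has compact support, for each $\varepsilon>0$ only finitely many cells have $A_Q>0$ and $\ell_Q\ge\varepsilon$. The other cells contribute $\lesssim_h\varepsilon^{p-1}\cC$ in $W^{1,1}$. So $\sum_Qu_Q$ converges in $W^{1,1}$, uniformly in time, and $u_1$ is continuous in $W^{1,1}$.

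On $\cO_1$ the sum is locally finite and its terms are $C^k$. By \eqref{newscale}, $W_1^{-1}\lesssim\min\{\lambda,\delta^{1/2}\}$ in the units of any cell. Hence $W_1^{-1}|\tilde u|_{k,1}\lesssim\lambda\nu$. By \eqref{newnorm},
\[
W_1^{-1}|w_d|_{k,1}\lesssim\frac{r_*^2\,\delta^{1/2}}{\rho(r_*+\delta)^2}\le\rho^{-1}r_*^{1/2}\lesssim_h\nu^{5/4}.
\]
At most $\lesssim h^{-7}$ dipoles contribute at a point. The total is at most $\nu$ if first $h$ and then $\nu$ are small.
\end{proof}

\section{The new error}

Differentiating $w_d$ in time produces the term $-X_d'\cdot\nabla$. Let $\sigma_d$ be the function $\sigma$ for the label $d$. By \eqref{blockeq} and the identity $\D(2cw_d)=c\cdot\nabla\curl w_d$ with $c=\tilde u(X_d(t),t)$,
\begin{equation}\label{wdeq}
\partial_t\curl w_d+\D(w_d^2+2\tilde uw_d)=\D\Big(\sigma_d\varphi_\rho(x-X_d)+E_d+2\big(\tilde u-\tilde u(X_d,t)\big)w_d\Big).
\end{equation}
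This holds in distributions on all of $\R^2\times\R$, because $w_d\to0$ in $L^2$ at the ends of $J_d$ and the terms under $\D$ are bounded in $L^1$.

We assign each unordered pair $\{d,d'\}$ of different labels to that one of their cells which has the larger $A_Q$, breaking ties arbitrarily. In addition to $R_Q^{\rm av}$ from \eqref{veq}, we define
\begin{align*}
R_Q^{\rm lin}&=(2u+v)\,v_Q,\\
R_Q^{\rm shift}&=\sum_{d\in Q}\sigma_d\big(\varphi_\rho(x-X_d)-\varphi_\rho(x-Y_d)\big),\\
R_Q^{\rm dip}&=\sum_{d\in Q}\Big(E_d+2\big(\tilde u-\tilde u(X_d,t)\big)w_d\Big),\\
R_Q^{\rm int}&=2\sum_{\{d,d'\}\text{ assigned to }Q}w_dw_{d'} .
\end{align*}
Let $R_{1,Q}$ be the sum of these five functions. It is supported in $Q$. In the original units we set $R_1=\sum_QR_{1,Q}$ on $\cO_1$, and $R_1=0$ elsewhere. We have
\[
u_1^2=u^2+(2u+v)v+\sum_d(w_d^2+2\tilde uw_d)+\sum_{d\ne d'}w_dw_{d'} .
\]
Adding \eqref{veq} and \eqref{wdeq}, over all cells and labels, to the equation for $(u,R)$ gives
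\begin{equation}\label{neweq}
\partial_t\curl u_1+\D(u_1^2)=\D R_1 .
\end{equation}
The summation is legitimate for the following reasons. In the original units, $\|v_Q(t)\|_{L^2}^2$, $\sum_{d\in Q}\|w_d(t)\|_{L^2}^2$, $\|R_Q(t)\|_{L^1}$ and $\|S_Q(t)\|_{L^1}$ are all $\lesssim_h\cM_Q$. The same holds for $\|R_{1,Q}(t)\|_{L^1}$, by Lemma \ref{lem:error} below. By \eqref{sums}, bounded overlap and $u\in L^\infty_tL^2_x$, all series of velocities converge in $L^2(\R^3)$ and all series under $\D$ converge in $L^1(\R^3)$.

\section{Estimates of the new error}

\begin{lemma}\label{lem:error}
The function $R_{1,Q}$ is $C^k$ on $\cO_1$, and in the units of $Q$
\[
|R_{1,Q}|_{k,1}\lesssim A\big(\lambda^9+h^{-9}\Phi(\delta)\one_{\{\delta\le2\rho\}}\big),\qquad\|R_{1,Q}(t)\|_{L^1}\lesssim_hA .
\]
\end{lemma}

\begin{proof}
The second bound follows from the first and Lemma \ref{lem:measure}. We prove the first term by term.

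\emph{Estimate of $R_Q^{\rm av}$.} Use the variables $(x/\rho,t/\rho^2)$. By Lemmas \ref{lem:coeff} and \ref{lem:average}, $R_Q^{\rm av}$ has supremum $\lesssim\rho^{-2}h^kA$ and $C^k$ norm $\lesssim\rho^{-2}A$ in these variables. By interpolation, its derivatives of order $n\le k$ are $\lesssim\rho^{-2}h^{k-n}A$. From \eqref{newscale} we have $\ell_1\lesssim h\rho$ and $T_1\lesssim h\rho^2$. Hence
\[
|R_Q^{\rm av}|_{k,1}\lesssim\rho^{-2}h^kA=h^{10N}A\le\lambda^9A .
\]

\emph{Estimates of $R_Q^{\rm lin}$ and $R_Q^{\rm shift}$.} By \eqref{vest}, $\|R_Q^{\rm lin}\|_{C^k}\lesssim_h\nu A$. By Lemma \ref{lem:traj}(ii) and $\|\sigma_d\|_{C^k}\lesssim_hA$, we have $\|R_Q^{\rm shift}\|_{C^k}\lesssim_h\nu^{1/5}A$. Both are at most $\lambda^9A$ if $\nu$ is small.

\emph{Estimate of $R_Q^{\rm dip}$.} Let $y=x-X_d(t)$ and $|y|\le2\rho$. By $\|\tilde u\|_{C^k(Q^*)}\lesssim\nu$ and Lemma \ref{lem:traj}(i),
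\[
\big|\partial_t^m\nabla^j\big(\tilde u-\tilde u(X_d,t)\big)\big|\lesssim\nu|y|\ \rho^{-m}|y|^{-m-j}\qquad(m+j\le k).
\]
So the product of this difference with $w_d$ has $|\cdot|_{k,1}$ norm
\[
\lesssim\frac{\nu|y|\,r_*^2}{\rho(r_*+|y|)^2}\le\frac{\nu\rho A}{|y|}\le A\,\Phi(\delta).
\]
Adding the bound \eqref{newnorm} for $E_d$ and summing over $\lesssim h^{-7}$ labels gives $h^{-9}A\Phi(\delta)\one_{\{\delta\le2\rho\}}$.

\emph{Estimate of $R_Q^{\rm int}$.} Consider $d\in Q$ and $d'\in Q'$ with $A_{Q'}\le A_Q$. The product $w_dw_{d'}$ vanishes unless $Q'$ equals $Q$ or is a neighbor of it. In that case both factors satisfy the first bound in \eqref{newnorm} with the radius $r_*$ of $Q$. Both $|x-X_d|$ and $|x-X_{d'}|$ are at least $\delta$, and by Lemma \ref{lem:traj}(iii) one of them is $\gtrsim\nu^{1/2}$. Therefore
\[
|w_dw_{d'}|_{k,1}\lesssim\frac{r_*^2}{\rho\nu}\,\frac{r_*^2}{\rho(r_*+\delta)^2}=A\,\frac{r_*}\nu\,\frac{r_*}{(r_*+\delta)^2}\le\nu^{3/2}A\,\Phi(\delta).
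\]
The product is supported in $\{\delta\le2\rho\}$. There are $\lesssim h^{-14}$ such pairs, and $h^{-14}\nu^{3/2}\le1$ for small $\nu$.
\end{proof}

\section{Proof of the main proposition}

We check that $(u_1,R_1,\kappa_1,\ell_1)$ has the required properties.

\emph{Items (ii)--(iv).} Item (ii) is contained in Lemma \ref{lem:velocity}. Item (iii) follows from Lemma \ref{lem:error} and \eqref{sums}. If $A_Q>0$, then $Q^*$ meets $\supp R$, and $Q^*$ has $D_\kappa$-diameter at most $\frac25\ell_Q$. Since $\kappa\ge1$ and $\ell\le1$, this gives (iv). Together with \eqref{neweq} and Lemma \ref{lem:velocity}, this proves part (a) of Definition \ref{def:controlled} and the claims on $u_1$ in part (b).

\emph{The pointwise bound on $R_1$.} We have $\ell_1\Phi(\delta)\lesssim1$, because $\ell_1\le\delta$ and $\ell_1\lesssim1$. By \eqref{newscale}, Lemma \ref{lem:error} and bounded overlap,
\[
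W_1^{-2}|R_1|_{k,1}\lesssim\lambda h^{-9}\nu^5=h^{N-8}\nu^5 .
\]
As $N\ge14$, the left side is at most $\nu^5$ for small $h$. This completes part (b).

\emph{The cost.} Let $P\in\cO_1$. On the $D_{\kappa_1}$-ball of radius $\ell_1(P)/2$ about $P$, the functions $\ell_1$ and $\delta$ stay within a factor $2$ of their values at $P$. If this ball meets $Q$, then $P\in Q^*$. So the function $\cA_1$ of the new tuple satisfies
\[
\cA_1\lesssim\sum_Q\one_{Q^*}\,\lambda\ell_1A_Q\big(\lambda^9+h^{-9}\Phi(\delta)\one_{\{\delta\le4\rho\}}\big),
\]
where each term is written in the units of its cell. The function $s\mapsto s^{1-p/2}$ is subadditive, and $(\lambda\ell_1)^{1-p/2}T_1^{-p}=\lambda^{1-p}\ell_1^{1-2p}$. Hence, in the original units,
\begin{equation}\label{costsum}
\int\cA_1^{1-p/2}T_1^{-p}\,dx\lesssim{\sum}^t\cC_Q\,(\Theta_Q+\Theta_Q'),
\end{equation}
with the following integrals over the time slice of $Q^*$, taken in the units of $Q$:
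\[
\Theta_Q=\lambda^{1-p}\lambda^{9(1-p/2)}\int\ell_1^{1-2p}\,dx,\qquad
\Theta_Q'=\lambda^{1-p}h^{-9(1-p/2)}\int_{\{\delta\le4\rho\}}\Phi(\delta)^{1-p/2}\ell_1^{1-2p}\,dx .
\]
By Lemma \ref{lem:measure}, $\int\ell_1^{1-2p}\,dx\lesssim\lambda^{1-2p}+h^{-7}\lambda^{3-2p}\lesssim\lambda^{1-2p}$. Since $9(1-p/2)>3$,
\[
\Theta_Q\lesssim\lambda^{5-3p}\le\lambda .
\]
On $\{\delta\le4\rho\}$ we have $\ell_1\gtrsim h\delta$. We apply Lemma \ref{lem:measure} again. The powers of $h$ add up to $(1-p)-9(1-\frac p2)+(1-2p)-7\ge-13$, and so
\[
\Theta_Q'\lesssim h^{-13}\rho^{1-p}\int_0^{4\rho}\Phi(s)^{1-p/2}s^{2-2p}\,ds .
\]
The three terms of $\Phi$ contribute
\begin{gather*}
\int_0^{4\rho}s^{2-2p}\,ds\lesssim\rho^{3-2p},\qquad\rho^{1-p/2}\int_0^{4\rho}s^{1-3p/2}\,ds\lesssim\rho^{3-2p},\\
\int_0^\infty\frac{r_*^{1-p/2}\,s^{2-2p}}{(r_*+s)^{2-p}}\,ds\lesssim r_*^{2-3p/2}.
\end{gather*}
The second integral converges because $p<\frac43$, and the third because $1<p<\frac32$. Since $N(4-3p)\ge14$, $r_*\le\nu^{5/2}$ and $2-\frac{3p}2>0$, we obtain for small $\nu$
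\[
\Theta_Q'\lesssim h^{-13}\rho^{4-3p}+h^{-13}\rho^{1-p}r_*^{2-3p/2}\lesssim h .
\]
Now \eqref{costsum} and \eqref{sums} give $\cC_1\lesssim h\,\cC$. For small $h$ this yields $\cC_1\le\frac12\cC$, and $\ell_1\le\lambda\ell\le\frac12\ell$. This proves (i) and part (c).

\emph{Choice of the parameters.} The integers $N$ and $k$ depend only on $p$. Each of the finitely many smallness conditions on $h$ involves only constants depending on $p$ and $k$. Each condition on $\nu$ involves only these constants and $h$. We fix $h$, then $\nu$, and let $M$ be the larger of the resulting constants in (ii) and (iii). None of these choices depends on the tuple $(u,R,\kappa,\ell)$. \qed

\begin{thebibliography}{BMNV23}

\bibitem[BC23]{BC23} E. Bru\`e and M. Colombo. Nonuniqueness of solutions to the Euler equations with vorticity in a Lorentz space. \emph{Comm. Math. Phys.} 403, 2023.

\bibitem[BCK24]{BCK24} E. Bru\`e, M. Colombo and A. Kumar. Flexibility of two-dimensional Euler flows with integrable vorticity. arXiv:2408.07934.

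\bibitem[BM23]{BM23} M. Buck and S. Modena. Non-uniqueness and energy dissipation for 2D Euler equations with vorticity in Hardy spaces. arXiv:2306.05948.

\bibitem[BM24]{BM24} M. Buck and S. Modena. Compactly supported anomalous weak solutions for 2D Euler equations with vorticity in Hardy spaces. arXiv:2405.19214.

\bibitem[BMNV23]{BMNV23} T. Buckmaster, N. Masmoudi, M. Novack and V. Vicol. \emph{Intermittent convex integration for the 3D Euler equations}. Ann. of Math. Studies 217, 2023.

\bibitem[BV19]{BV19} T. Buckmaster and V. Vicol. Nonuniqueness of weak solutions to the Navier--Stokes equation. \emph{Ann. of Math.} 189, 2019.

\bibitem[CCFS08]{CCFS08} A. Cheskidov, P. Constantin, S. Friedlander and R. Shvydkoy. Energy conservation and Onsager's conjecture for the Euler equations. \emph{Nonlinearity} 21, 2008.

\bibitem[CD18]{CD18} M. Colombo and L. De Rosa. Regularity in time of H\"older solutions of Euler and hypodissipative Navier--Stokes equations. arXiv:1811.12870.

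\bibitem[CET94]{CET94} P. Constantin, W. E and E. S. Titi. Onsager's conjecture on the energy conservation for solutions of Euler's equation. \emph{Comm. Math. Phys.} 165, 1994.

\bibitem[Cho26]{Cho26} H. Choi. Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity. arXiv:2610.37653.

\bibitem[CL22]{CL22} A. Cheskidov and X. Luo. Sharp nonuniqueness for the Navier--Stokes equations. \emph{Invent. Math.} 229, 2022.

\bibitem[CLNS16]{CLNS16} A. Cheskidov, M. C. Lopes Filho, H. J. Nussenzveig Lopes and R. Shvydkoy. Energy conservation in two-dimensional incompressible ideal fluids. \emph{Comm. Math. Phys.} 348, 2016.

\bibitem[Coi26]{Coi26} M. P. Coiculescu. Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$, Parts I and II. arXiv:2610.30655 and arXiv:2611.10211.

\bibitem[DDMP23]{DDMP23} J. D\'avila, M. del Pino, M. Musso and S. Parmeshwar. Global in time vortex configurations for the 2D Euler equations. arXiv:2310.07238.

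\bibitem[DS09]{DS09} C. De Lellis and L. Sz\'ekelyhidi Jr. The Euler equations as a differential inclusion. \emph{Ann. of Math.} 170, 2009.

\bibitem[DT19]{DT19} L. De Rosa and R. Tione. Sharp energy regularity and typicality results for H\"older solutions of incompressible Euler equations. arXiv:1908.03529.

\bibitem[GR85]{GR85} J. Garc\'ia-Cuerva and J. L. Rubio de Francia. \emph{Weighted norm inequalities and related topics}. North-Holland, 1985.

\bibitem[HQSZ26]{HQSZ26} T. Y. Hou, X. Qin, P. Song and W. Zhang. Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity. arXiv:2610.40553.

\bibitem[IO14]{IO14} P. Isett and S.-J. Oh. On nonperiodic Euler flows with H\"older regularity. arXiv:1402.2305.

\bibitem[Ise13]{Ise13} P. Isett. Regularity in time along the coarse scale flow for the incompressible Euler equations. arXiv:1307.0565.

\bibitem[MvH94]{MvH94} V. V. Meleshko and G. J. F. van Heijst. On Chaplygin's investigations of two-dimensional vortex structures in an inviscid fluid. \emph{J. Fluid Mech.} 272, 1994.

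\bibitem[Sch93]{Sch93} V. Scheffer. An inviscid flow with compact support in space-time. \emph{J. Geom. Anal.} 3, 1993.

\bibitem[SV10]{SV10} D. Smets and J. Van Schaftingen. Desingularization of vortices for the Euler equation. \emph{Arch. Ration. Mech. Anal.} 198, 2010.

\bibitem[Vis18]{Vis18} M. Vishik. Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Parts I and II. arXiv:1805.09426 and arXiv:1805.09440.

\bibitem[Yud63]{Yud63} V. I. Yudovich. Non-stationary flows of an ideal incompressible fluid. \emph{Zh. Vychisl. Mat. Mat. Fiz.} 3, 1963.

\end{thebibliography}
\end{document}
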